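\documentclass[oneside,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\crad}{crad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Perm}{Perm}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}

\title{The Diameter of Random Translation Surfaces of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the flat diameter of a unit-area translation surface of genus $g$ sampled from the Masur--Veech measure. Masur, Rafi, and Randecker asked whether its expectation tends to zero in every stratum as $g\to\infty$. We answer this question for every connected component. On non-hyperelliptic components, the expected diameter is $O((\log g)^{3/2}\log\log g/\sqrt g)$, uniformly in the orders of the zeros. In the principal stratum it is at least $(1-o(1))\log g/\sqrt{8\pi g}$. On hyperelliptic components the answer is negative: the heights of the cylinders converge to a Poisson point process, and the expected diameter tends to $3/4$. The proofs use Palm distributions at cuts, saddle connections, and cylinders.
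\end{abstract}

\maketitle

\section{Introduction}

\subsection{Translation surfaces and their flat metrics}

A nonzero holomorphic one-form on a compact Riemann surface of genus $g$ defines a flat metric, with a cone point of angle $2\pi(k+1)$ at each zero of order $k$. The resulting \emph{translation surfaces} are sorted into strata $\cH(\kappa)$ by the orders $\kappa=(k_1,\ldots,k_n)$ of their zeros. Throughout,
\[
\theta_i:=k_i+1,\qquad D:=\theta_1+\cdots+\theta_n=2g-2+n.
\]

A stratum has at most three connected components. Each of $\cH(2g-2)$ and $\cH(g-1,g-1)$ has a \emph{hyperelliptic} component~\cite{KZ03}. If $\mathcal C$ is a component or a whole stratum, $\E_{\mathcal C}$ denotes expectation for the Masur--Veech probability measure on its unit-area locus. We are interested in the size of a typical surface when $g$ is large.

\subsection{Covering radius and diameter}

The \emph{covering radius} $\crad(X)$ is the largest distance from a point of $X$ to the set of zeros. Masur, Rafi, and Randecker~\cite[Theorem~1 and Proposition~3]{MRR22} proved that every unit-area surface has $\crad(X)\ge c/\sqrt g$, and that for large $g$ every stratum satisfies
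\begin{equation}\label{equ:MRR}
\E_{\cH(\kappa)}[\crad]\le 20\sqrt{\frac{\log g}{g}}.
\end{equation}
Since $X$ is connected and is covered by $n$ balls of radius $\crad(X)$,
\begin{equation}\label{equ:trivial}
\crad(X)\le\diam(X)\le 2n\crad(X).
\end{equation}
Hence the expected diameter tends to zero in $\cH(2g-2)$. In the principal stratum, where $n=2g-2$, these inequalities give only $O(\sqrt{g\log g})$.

The introduction of~\cite{MRR22} leaves open whether the expected diameter tends to zero in every stratum. It also notes that the question is open for the hyperelliptic component of $\cH(2g-2)$, whose volume is too small for~\eqref{equ:MRR} to say anything. We settle both questions.

\subsection{Non-hyperelliptic components}

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that, if $\mathcal C$ is a stratum of genus $g\ge3$ or a non-hyperelliptic component of such a stratum, then
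\[
\E_{\mathcal C}[\diam]\le C\,\frac{(\log g)^{3/2}\log\log g}{\sqrt g}.
\]
\end{theorem}

Thus $\E_{\mathcal C}[\diam]=g^{-1/2+o(1)}$, uniformly in $\mathcal C$. The next result shows that the rate in~\eqref{equ:MRR} does not extend to the diameter.

\begin{theorem}\label{thm:lower}
Consider a sequence of strata with $n\to\infty$, and put $k=\max_ik_i$. For every $\varepsilon>0$, a random unit-area surface satisfies
\[
\diam(X)\ge(1-\varepsilon)\frac{\log n}{\sqrt{2\pi kD}}
\]
with probability tending to one. In the principal stratum, the expected diameter is therefore at least $(1-o(1))\log g/\sqrt{8\pi g}$.
\end{theorem}

For the principal stratum the two bounds differ by a factor of order $\sqrt{\log g}\,\log\log g$. We do not close this gap. We expect the lower bound to be asymptotically exact.

\subsection{Hyperelliptic components}

A \emph{cylinder} is a maximal family of parallel closed geodesics avoiding the zeros. Its \emph{modulus} is its height divided by its circumference.

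\begin{theorem}\label{thm:hyp}
Let $g\to\infty$ along hyperelliptic components $\mathcal C$. The heights of the cylinders of a random unit-area surface converge in distribution to the Poisson point process $\mathsf h_1>\mathsf h_2>\cdots$ on $(0,\infty)$ with intensity $\frac{2}{\pi t^3}\,dt$. Moreover,
\[
\crad\xrightarrow{d}\frac{\mathsf h_1}{2},\qquad
\diam\xrightarrow{d}\frac{\mathsf h_1+\mathsf h_2}{2},\qquad
\E_{\mathcal C}[\crad]\to\frac12,\qquad
\E_{\mathcal C}[\diam]\to\frac34 .
\]
\end{theorem}

Consequently, along a sequence of components with $g\to\infty$, the expected diameter tends to zero if and only if all but finitely many of them are non-hyperelliptic.

\subsection{Related literature}

The questions of~\cite{MRR22} are modeled on work of Mirzakhani~\cite{Mir13}. She proved that a Weil--Petersson random hyperbolic surface has diameter of order $\log g$, which becomes $\log g/\sqrt g$ after scaling to unit area.

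For translation surfaces, Masur--Rafi--Randecker~\cite{MRR25} found a Poisson limit for the lengths of saddle connections at scale $1/g$. Fu and Sanchez~\cite{FS26} extended it to holonomy vectors, and used Palm distributions to show that slope gaps become independent and exponential. Bowen--Rafi--Vallejos~\cite{BRV} announced a Benjamini--Schramm limit. These results are local and do not bound the distance between two typical points.

The paper~\cite{FS26} also reports ongoing work of Forni, Rafi, and Zorich on quadratic differentials of genus zero with many poles. We have not seen that work, and it may be related to Theorem~\ref{thm:hyp}.

\subsection{Proof strategy}

We take from~\cite{FS26} the following scheme. One regards geometric objects on a random surface as a point process and passes to the surface seen from one of them. Large genus volumes and Siegel--Veech constants then supply the intensity. We apply this scheme to three kinds of objects.

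For Theorem~\ref{thm:upper}, the objects are cuts of the Delaunay triangulation. As in Mirzakhani's estimate of the Cheeger constant, we bound their intensity by a product of two volumes. To close up the two sides of a cut, we attach a cylinder of large modulus to each boundary edge. These cylinders mark the cut, so the surgery has controlled multiplicity. It follows that the triangulation expands.

For Theorem~\ref{thm:lower}, the objects are the saddle connections leaving a zero. Collapsing the first segment of a shortest path leaves a shortest path on a new random surface, which permits an induction.

For Theorem~\ref{thm:hyp}, the objects are tall cylinders. We show that the surface seen from a tall cylinder, with that cylinder removed, is asymptotically a new random hyperelliptic surface. This is an approximate form of Mecke's characterization of the Poisson process~\cite[Chapter~4]{LP18}.

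\subsection*{Disclosure of AI use}
The results and the text of this paper were produced by an AI system.

\section{Preliminaries}

All constants implicit in $O(\cdot)$, $\lesssim$, and $\asymp$ are absolute.

\subsection{Strata and their volumes}

In auxiliary strata we allow $k_i=0$, and we count such marked points as zeros. A triangulation by saddle connections has $2D$ triangles and $3D$ edges. Choose a spanning tree of its dual graph. The vectors of the $D+1$ edges not dual to the tree are period coordinates, and they define the Lebesgue measure $\mathrm{Leb}$ on the stratum.

In the proofs we use the measure
\[
m:=e^{-\Area}\,\mathrm{Leb},
\]
and write $\PP$ and $\E$ for the corresponding probability and expectation. Under $\PP$, the area has the Gamma distribution with parameter $D+1$. The surface rescaled to unit area is independent of the area and has the Masur--Veech distribution. In particular, lengths under $\PP$ are about $\sqrt D$ times those in the introduction.

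With labeled zeros, $m(\cH(\kappa))=\frac12D!\Vol(\kappa)$, where $\Vol$ is normalized as in~\cite{EMZ03}. By Aggarwal~\cite{Agg20} and Chen--M\"oller--Sauvaget--Zagier~\cite[Theorem~1.5]{CMSZ20}, $\Vol(\kappa)\prod_i\theta_i=4+O(1/g)$ when all $k_i\ge1$. Adding a marked point multiplies the total mass by $D+1$. Hence, for all strata, including marked tori,
\begin{equation}\label{equ:volume}
m(\cH(\kappa))\asymp\frac{D!}{\prod_i\theta_i},
\qquad\text{equivalently}\qquad
W(\theta)\asymp\Perm(\theta).
\end{equation}
Here $\theta$ is the multiset of the $\theta_i$, $W(\theta)$ is the mass of the stratum with unlabeled zeros, and $\Perm(\theta)$ is the number of permutations of $D$ letters with cycle lengths $\theta$.

The hyperelliptic components have volumes~\cite{AEZ16}
\begin{equation}\label{equ:AEZ}
\frac{2\pi^{2g}}{(2g+1)!}\,\frac{(2g-3)!!}{(2g-2)!!}
\qquad\text{and}\qquad
\frac{8\pi^{2g}}{(2g+2)!}\,\frac{(2g-2)!!}{(2g-1)!!}.
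\end{equation}
The ratio of the odd and even spin volumes is $1+O(1/g)$ by~\cite[Theorem~1.6]{CMSZ20}. So every non-hyperelliptic component carries a definite proportion of its stratum, and it suffices to prove Theorem~\ref{thm:upper} for whole strata.

\subsection{Palm distributions and Siegel--Veech constants}

Suppose each surface carries a countable family of objects, each with a holonomy vector $v$. The \emph{Campbell measure} on pairs consisting of a surface and an object is the product of $m$ and counting measure. Its conditional distribution given $v$ is the \emph{Palm distribution} at $v$.

We use two intensities. By~\cite[Theorem~5]{MRR22} (see also~\cite{Agg19}), the Siegel--Veech constant of a stratum without marked points is $O(g^2)$. Since $\E[1/\Area]=1/D$, this means
\begin{equation}\label{equ:SV}
\E\,\#\{\text{saddle connections of length at most }r\}\lesssim Dr^2 .
\end{equation}
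By~\cite[Theorem~1.3]{CMSZ20}, the Siegel--Veech constant for saddle connections joining distinct zeros $z_i$ and $z_j$ is exactly $\theta_i\theta_j$, if homologous saddle connections are counted once. That is,
\begin{equation}\label{equ:hom}
\E\,\#\{\text{homology classes of saddle connections from $z_i$ to $z_j$ with holonomy in }dv\}=\frac{\theta_i\theta_j}{D}\,dv .
\end{equation}

\subsection{Discs, cylinders, and Delaunay triangulations}

A \emph{disc} will mean an open Euclidean disc immersed in the complement of the zeros. The first lemma is standard; compare~\cite{MS91} and~\cite[Section~2]{MRR22}.

\begin{lemma}\label{lem:cylinders}
\begin{enumerate}
\item The cylinders of modulus greater than $1$ are pairwise disjoint, and there are at most $D$ of them.
\item Let $x$ be at distance $\rho$ from the zeros. Either the disc of radius $\rho/2$ about $x$ is embedded, or $x$ lies in a cylinder of circumference less than $\rho$ and height greater than $\rho$.
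\end{enumerate}
\end{lemma}

\begin{proof}
If two cylinders overlap, the circumference of each is at least the height of the other. Disjoint cylinders are unions of triangles of a common triangulation, and each uses at least two. This proves~(1).

For~(2), suppose two points of the smaller disc, differing by a vector $w$, are identified. By continuation, so are any two points of the disc of radius $\rho$ that differ by $w$. As $|w|<\rho$, this gives a band of closed geodesics through $x$ of width at least $\sqrt3\rho$.
\end{proof}

Almost every surface has a unique Delaunay triangulation, dual to the Voronoi decomposition of its zeros~\cite{MS91}. Its circumradii are at most $\crad(X)$. At every edge the two opposite angles have sum less than $\pi$; we call this the \emph{Delaunay inequality}.

A \emph{piece} is a connected surface obtained by gluing triangles along sides by translations, with some sides left free. It is a \emph{Delaunay piece} if the Delaunay inequality holds at every glued edge. The following uniqueness is well known; see~\cite{BS07}.

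\begin{lemma}\label{lem:unique}
The triangulation of a Delaunay piece is determined by its metric and its vertices.
\end{lemma}

\begin{proof}
Let $\mathcal T$ and $\mathcal T'$ be two such triangulations. Define $f_{\mathcal T}(x)=R^2-|x-o|^2$ on each triangle with circumcenter $o$ and circumradius $R$. In a chart, $f_{\mathcal T}+|x|^2$ is the piecewise affine interpolation of $|x|^2$, and it has a strictly convex crease along each glued edge. Along an edge of $\mathcal T'$, the function $f_{\mathcal T}-f_{\mathcal T'}$ is therefore convex and vanishes at both ends. It is negative wherever this edge crosses an edge of $\mathcal T$. By symmetry it is also positive there. So no edges cross, and $\mathcal T=\mathcal T'$.
\end{proof}

\section{Expansion of Delaunay triangulations}

In this section $\cH(\kappa)$ is a stratum without marked points. Put
\[
L:=120\sqrt{\log D},\qquad \Ent(p):=-p\log p-(1-p)\log(1-p).
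\]
A Delaunay edge is \emph{short} if its length is at most $L$, and \emph{long} otherwise. For a set $Y$ of Delaunay triangles, $\partial Y$ is the set of edges separating $Y$ from its complement.

\begin{proposition}\label{prop:expansion}
There is an absolute constant $c>0$ such that, with probability $1-O(D^{-10})$, every set $Y$ of Delaunay triangles with only short edges in $\partial Y$ satisfies
\[
|\partial Y|\ge\frac{cD}{\log D}\,\Ent\Bigl(\frac{|Y|}{2D}\Bigr).
\]
\end{proposition}

\subsection{The generic subset}

We first discard two sets of small measure. The first estimate uses the removal of a parallelogram, an idea from~\cite{MRR22}.

\begin{lemma}\label{lem:disc}
The probability that $X$ contains an embedded disc of radius $L/4$ is $O(D^{-10})$.
\end{lemma}

\begin{proof}
Put $s=L/20$, so that the disc has radius $5s$. Choose a point $x$ within distance $1$ of its center, and vectors $u,v$ within distance $1$ of $(s,0)$ and $(0,s)$. Remove the parallelogram with corner $x$ and sides $u,v$, and glue its opposite sides. The result lies in $\cH(\kappa,2)$, and its area is smaller by at least $s^2-2s\ge s^2/2$.

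The periods of $X$ together with $x,u,v$ are period coordinates of the new surface, so the construction preserves Lebesgue measure. Every saddle connection from the new zero, other than $u$ and $v$, must leave the disc. It thus has length at least $3s-3>s+1$, so $(X,x,u,v)$ can be recovered from the new surface. If $p$ is the probability in question,~\eqref{equ:volume} gives
\[
\pi^3e^{s^2/2}\,p\le \frac{m(\cH(\kappa,2))}{m(\cH(\kappa))}\lesssim D^3 .
\]
Since $e^{s^2/2}=D^{18}$, the lemma follows.
\end{proof}

Call $X$ \emph{$\eta$-stable} if the following holds whenever its Delaunay triangles are deformed so that each side vector moves by at most $\eta$. The triangles stay nondegenerate, the total area changes by at most $1$, and the Delaunay inequality holds at each edge whose two sides still match.

\begin{lemma}\label{lem:stable}
There is an absolute constant $K>0$ such that $X$ is $D^{-K}$-stable with probability $1-O(D^{-10})$.
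\end{lemma}

\begin{proof}
By~\eqref{equ:SV} and Markov's inequality, we may assume that the area is at most $D^{12}$ and that no saddle connection is shorter than $D^{-6}$. Then $\crad(X)\le D^{O(1)}$ by Lemma~\ref{lem:cylinders}(2). The area of a triangle is the product of its sides divided by four times its circumradius. So the sides, areas, and altitudes of all Delaunay triangles lie between $D^{-O(1)}$ and $D^{O(1)}$. It remains to show that the Delaunay inequalities hold with a margin.

Develop two adjacent triangles with vertices $0,b,a$ and $0,c,b$, and set
\[
M(a,b,c):=(b\wedge c)\,aa^{\mathsf T}+(c\wedge a)\,bb^{\mathsf T}+(a\wedge b)\,cc^{\mathsf T}.
\]
The polynomial $\tr M$ is the in-circle determinant, whose sign decides the Delaunay inequality. Let $\nu$ be a unit normal to $b$, and let $p,q$ be the two altitudes over $b$. Then $|\nu^{\mathsf T}M\nu|=|b|\,pq(p+q)$. Hence, for some absolute $K_1$,
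\begin{equation}\label{equ:triple}
|a|,|b|,|c|\le D^{K_1},\qquad \|M\|\ge D^{-K_1}.
\end{equation}
It suffices to find $K_2$ such that, with probability $1-O(D^{-10})$, every triple of saddle connections satisfying~\eqref{equ:triple} has $|\tr M|\ge D^{-K_2}$.

Replace $X$ by $hX$, where $h$ is uniform in a fixed compact neighborhood of the identity in $\mathrm{SL}(2,\mathbb R)$. This preserves $\PP$ and replaces $M$ by $hMh^{\mathsf T}$. The matrix $h^{\mathsf T}h$ has bounded density on a compact part of the hyperboloid of symmetric matrices of determinant one. Every plane through the origin is transverse to this hyperboloid. So, for fixed $M\neq0$, the probability that $|\tr(hMh^{\mathsf T})|\le\varepsilon\|M\|$ is $O(\varepsilon)$. By~\eqref{equ:SV}, outside an event of probability $O(D^{-10})$, only $D^{O(1)}$ triples on $X$ are relevant. A union bound gives $K_2$.
\end{proof}

\subsection{Closing up a piece}

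Let $\mathcal Y(F,B,\vartheta)$ be the set of Delaunay pieces with $F$ triangles and $B\ge2$ labeled free sides, each of length at most $2L$, whose interior cone angles form the multiset $2\pi\vartheta$. The boundary vectors $v_1,\ldots,v_B$ have sum zero. Given a spanning tree of the dual graph, we use as coordinates $v_1,\ldots,v_{B-1}$ and the vectors of the glued edges not dual to the tree. This defines $m=e^{-\Area}\mathrm{Leb}$ on $\mathcal Y(F,B,\vartheta)$, independently of the tree.

\begin{lemma}\label{lem:closing}
For $F\le2D$ and $B\le3D$,
\[
m\bigl(\mathcal Y(F,B,\vartheta)\bigr)\le D^{O(B)}\sum_{\theta'}\Perm(\theta'),
\]
where $\theta'$ ranges over the multisets with sum $(F+3B-2)/2$ obtained from $\vartheta$ by adding at most $2B$ entries.
\end{lemma}

\begin{proof}
To the $i$-th free side attach a cylinder with waist vector $v_i$, arbitrary twist, and height greater than $|v_i|$. It consists of two triangles, and its other end is a new free side with vector $v_i$.

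We next close the new free sides. While at least three remain, their vectors have sum zero, so two of them, $u$ and $u'$, make an angle of at least $2\pi/3$. Choose such a pair by a fixed Borel rule. Outside a null set, $u$ and $u'$ are not parallel. Attach to these two sides a triangle with boundary vectors $-u$, $-u'$, $u+u'$, taken in the cyclic order that is positively oriented. Its area is
\[
\tfrac12|u\wedge u'|\le\tfrac{\sqrt3}{2}\,|u\cdot u'|=\tfrac{\sqrt3}{4}\bigl(|u|^2+|u'|^2-|u+u'|^2\bigr).
\]
When two free sides remain, glue them together. The $B-2$ added triangles form a tree, and their total area is at most $\sum_i|v_i|^2$.

We obtain a closed translation surface with $F+3B-2$ triangles, all of whose vertices we mark. Each vertex is an interior vertex of the piece or lies on the boundary of an added cylinder. So the surface belongs to one of the strata $\theta'$ in the statement. The coordinates of the piece, together with one crossing vector for each cylinder, are period coordinates on that stratum.

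For the $i$-th cylinder, the integral of $e^{-\Area}$ over its twist and height equals $e^{-|v_i|^2}$. The construction therefore loses at most a factor $e^{2\sum|v_i|^2}\le D^{O(B)}$ in weight.

By Lemma~\ref{lem:cylinders}(1), there are at most $D^{O(B)}$ ways to choose $B$ cylinders of modulus greater than $1$ on the closed surface, with one boundary component of each. Such a choice determines the crossing vectors and the piece. It determines the triangulation of the piece by Lemma~\ref{lem:unique}. The construction is thus at most $D^{O(B)}$-to-one, and~\eqref{equ:volume} completes the proof.
\end{proof}

The gain comes from the following count.

\begin{lemma}\label{lem:permutations}
Let $\theta^*$ be a multiset of positive integers with sum $N=N_1+N_2$, where $N_1,N_2\ge1$, and with at most $b$ entries equal to $1$. Then
\[
\sum\Perm(\theta^1)\Perm(\theta^2)\le2^b(N+1)\,e^{-\frac12N\Ent(N_1/N)}\Perm(\theta^*),
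\]
where the sum is over the splittings $\theta^*=\theta^1\sqcup\theta^2$ with sums $N_1$ and $N_2$.
\end{lemma}

\begin{proof}
The left side counts the permutations of type $\theta^*$ that preserve a given set of $N_1$ letters. It equals $\Perm(\theta^*)\,J/\binom N{N_1}$, where $J$ is the number of invariant sets of size $N_1$ of one such permutation. Assume $N_1\le N_2$ and put $x=\sqrt{N_1/N_2}$. Then
\[
J\le x^{-N_1}\prod_i\bigl(1+x^{\theta^*_i}\bigr)\le2^bx^{-N_1}(1+x^2)^{N/2}=2^be^{\frac12N\Ent(N_1/N)}.
\]
Finally, $\binom N{N_1}\ge e^{N\Ent(N_1/N)}/(N+1)$.
\end{proof}

\subsection{The intensity of cuts}

We can now prove Proposition~\ref{prop:expansion}.

\begin{proof}
Call a set $Y$ of Delaunay triangles a \emph{bond} if $Y$ and its complement $Y'$ are nonempty and connected in the dual graph, and all edges of $\partial Y$ are short. Fix $F$ and $B$; necessarily $2\le B\le3D$ if a bond with $|\partial Y|=B$ exists. Let $\eta=D^{-K}$ be as in Lemma~\ref{lem:stable}. Let $E_{F,B}$ be the expected number of bonds with $|Y|=F$ and $|\partial Y|=B$, counted only on $\eta$-stable surfaces. We work with unlabeled zeros.

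Given such a bond, label its boundary edges. Choose spanning trees of $Y$ and $Y'$ by a rule depending only on their labeled combinatorial types. Let $(x,v)$ and $(x',-v)$ be the coordinates of the two pieces, where $v=(v_1,\ldots,v_{B-1})$. The two trees and the last boundary edge span the dual graph of $X$. Hence $(x,x',v)$ are period coordinates of $X$.

The two pieces share the variable $v$, so we decouple them. For $u\in\mathbb C^{B-1}$ with all $|u_i|\le\eta/B$, let $Y_u$ be the piece with coordinates $(x,v+u)$. Every edge vector moves by at most $\eta$. By stability, $Y_u$ is a Delaunay piece with the same interior cone angles as $Y$, and its area exceeds that of $Y$ by at most $1$. The map
\[
(X,Y,u)\longmapsto(Y_u,Y')
\]
preserves Lebesgue measure. It is injective, because $u$ is found by comparing the two boundaries. Therefore
\[
e^{-1}\Bigl(\frac{\pi\eta^2}{B^2}\Bigr)^{B-1}W(\theta)\,E_{F,B}
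\le\sum_{\vartheta,\vartheta'}m\bigl(\mathcal Y(F,B,\vartheta)\bigr)\,m\bigl(\mathcal Y(2D-F,B,\vartheta')\bigr).
\]
At most $B$ zeros lie on $\partial Y$, so here $\vartheta\sqcup\vartheta'$ is $\theta$ with at most $B$ entries deleted.

Apply Lemma~\ref{lem:closing} to both factors. This produces pairs $(\theta^1,\theta^2)$ with sums
\[
N_1=\frac{F+3B-2}2,\qquad N_2=\frac{2D-F+3B-2}2,\qquad N=N_1+N_2\le D+3B.
\]
Each pair occurs at most $D^{O(B)}$ times. The union $\theta^*=\theta^1\sqcup\theta^2$ arises from $\theta$ by deleting at most $B$ entries and adding at most $4B$. So there are at most $D^{O(B)}$ possible unions, and each has at most $4B$ entries equal to $1$. Each also satisfies $\Perm(\theta^*)\le D^{O(B)}\Perm(\theta)$, since deleting a cycle divides the order of the centralizer by at most $D$, and adding one does not decrease it.

The quantity $N\Ent(N_1/N)$ increases with both $N_1$ and $N_2$. Lemma~\ref{lem:permutations} and~\eqref{equ:volume} now give, for an absolute constant $C_1$,
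\[
E_{F,B}\le D^{C_1B}\exp\Bigl(-\frac D2\Ent\Bigl(\frac F{2D}\Bigr)\Bigr).
\]
Take $c=1/(2C_1+24)$. For every pair $(F,B)$ violating the inequality of the proposition, $E_{F,B}\le D^{-12B}$. Summing over $F$ and $B$ proves the proposition for bonds.

Finally, let $Y$ be any set with only short boundary edges. Every cut in a connected graph is a disjoint union of minimal cuts, so $\partial Y=\bigsqcup_j\partial Y_j$ for some bonds $Y_j$. Then $\mathbf 1_Y+\sum_j\mathbf 1_{Y_j}$ is constant modulo $2$. Evaluate these indicators at a uniformly random triangle. Subadditivity of entropy gives $\Ent(|Y|/2D)\le\sum_j\Ent(|Y_j|/2D)$, and the inequality for $Y$ follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

\begin{proof}
Suppose $X$ satisfies the conclusion of Proposition~\ref{prop:expansion} and has no embedded disc of radius $L/4$. We claim that
\begin{equation}\label{equ:diam-crad}
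\diam(X)\lesssim\crad(X)\,\log D\,\log\log D .
\end{equation}

Call a maximal set of triangles connected through long edges a \emph{cluster}. Every point of the Voronoi edge dual to a long edge is at distance at least $L/2$ from the zeros. By Lemma~\ref{lem:cylinders}(2), it lies in a cylinder of modulus greater than $1$. These cylinders are open and disjoint. So, in a cluster with more than one triangle, all circumcenters lie in a single such cylinder. Its height is at most $2\crad(X)$, and its diameter is at most $3\crad(X)$. Since adjacent triangles meet and each has diameter at most $2\crad(X)$, crossing a cluster costs $O(\crad(X))$.

Let $Y_0$ be a cluster, and obtain $Y_{j+1}$ from $Y_j$ by adding all adjacent clusters. All edges of $\partial Y_j$ are short. Put $u_j=\log(2D/|Y_j|)$. By Proposition~\ref{prop:expansion},
\[
|Y_{j+1}|\ge|Y_j|+\frac{|\partial Y_j|}3\ge|Y_j|\Bigl(1+\frac{c\,u_j}{6\log D}\Bigr).
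\]
Hence $u_{j+1}\le(1-c'/\log D)\,u_j$ for an absolute $c'>0$. After $O(\log D\log\log D)$ steps, $Y_j$ contains more than half of the triangles. Two such sets intersect, which proves~\eqref{equ:diam-crad}.

Inequality~\eqref{equ:diam-crad} is invariant under scaling, so it fails for a random unit-area surface with probability $O(D^{-10})$. By~\eqref{equ:MRR}, the surfaces where it holds contribute the required amount to the expectation.

On a unit-area surface with $\crad(X)>t\ge2$, Lemma~\ref{lem:cylinders}(2) gives a cylinder of height greater than $t$, and so a saddle connection shorter than $1/t$. This has probability $O(D^2/t^2)$. By~\eqref{equ:trivial}, the surfaces where~\eqref{equ:diam-crad} fails contribute at most a constant times
\[
D\Bigl(D^6\cdot D^{-10}+\int_{D^6}^\infty\frac{D^2}{t^2}\,dt\Bigr)=2D^{-3}.\qedhere
\]
\end{proof}

\section{Shortest paths}

Theorem~\ref{thm:lower} follows from an inequality with no error term.

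\begin{proposition}\label{prop:paths}
Consider any stratum, with labeled zeros and with marked points allowed. Let $z$ be a zero of cone angle $2\pi\theta_z$, and suppose all other zeros have order at most $k$, where $k\ge1$. Let $N_j(r)$ be the number of zeros $y\ne z$ with $\dist(z,y)\le r$ that are joined to $z$ by some shortest path made of exactly $j$ saddle connections. Then
\[
\E N_j(r)\le\theta_z\,k^{j-1}\frac{(2\pi r^2)^j}{(2j)!}.
\]
\end{proposition}

\subsection{The Palm distribution at a saddle connection}

We recall the collapsing construction of Eskin--Masur--Zorich~\cite[Sections~8--9]{EMZ03}, which is also used in~\cite{MRR25,FS26}.

Let $\Gamma$ be a maximal family of $p$ homologous saddle connections from $z$ to another zero $z'$, with holonomy $v$. Almost surely no other saddle connection from $z$ is parallel to $v$. Cut along $\Gamma$, and glue together the two boundary segments of each component. This gives $p$ closed surfaces. In the $a$-th one, let $z$ and $z'$ have cone angles $2\pi b_a$ and $2\pi c_a$. Then
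\begin{equation}\label{equ:angles}
\sum_a(c_a-1)=\theta_{z'}-p\le k .
\end{equation}

In the $a$-th surface, cut along the $b_a$ segments with holonomy $v$ that leave $z$. One ends at $z'$, and the others end at regular points. Glue together the two banks of each of the $b_a$ sectors at $z$. This replaces $z$ by unmarked regular points. It merges the endpoints into one zero $z_a$ of cone angle $2\pi\theta_a$, where $\theta_a=b_a+c_a-1$. Call the result $X_a$. A neighborhood of $z'$ becomes a sector $S_a$ of angle $2\pi c_a$ at $z_a$, bounded by rays in the direction $-v$. There are $\theta_a$ possible positions for this sector.

The construction can be reversed whenever no $X_a$ has a saddle connection parallel to $v$, so $v$ need not be short. It preserves total area, and $v$ together with the periods of the $X_a$ are period coordinates of $X$. Now condition the Palm distribution at $v$ on the discrete data: $p$, the angles, and the assignment of the other zeros to components. Then each $X_a$ has distribution $\PP$ on its stratum, and the position of $S_a$ is uniform given $X_a$.

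\subsection{Proof of Proposition~\ref{prop:paths} and Theorem~\ref{thm:lower}}

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Summing~\eqref{equ:hom} over $z'$ shows that the families $\Gamma$ leaving $z$ have intensity at most $\theta_z\,dv$. This gives the case $j=1$. We argue by induction on $j$, for all strata at once.

Let $y$ be counted by $N_j(r)$, through a path whose first segment belongs to $\Gamma$. The rest of the path has length $\ell=\dist(z,y)-|v|$. Apart from its initial point, it lies outside the closed ball of radius $|v|$ about $z$, and this ball contains all the cuts. So it survives as a path of $j-1$ saddle connections from $z_a$ to $y$ in some $X_a$.

Let $\sigma$ be any path from $z_a$ to $y$ in $X_a$. After its last point on the cuts, it is a path in $X$ starting within distance $|v|$ of $z$. Its length is therefore at least $\ell$, and $\dist_{X_a}(z_a,y)=\ell$.

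If $\sigma$ has length exactly $\ell$, it meets the cuts only at $z_a$. Preceded by a segment with holonomy $v$, it is then a shortest path in $X$. Almost surely its first segment is not parallel to $v$. So it cannot start at a regular point of $X$. It must leave $z_a$ inside $S_a$, at an angle of at least $\pi$ from both boundary rays. A given ray at $z_a$, not parallel to $v$, has this property for exactly $c_a-1$ of the $\theta_a$ positions of $S_a$.

For each zero $y$ of $X_a$, fix one shortest path from $z_a$, independently of $S_a$, and apply this observation to it. By the induction hypothesis and~\eqref{equ:angles}, the Palm expectation of the number of zeros counted through $\Gamma$ is at most
\[
\sum_a\frac{c_a-1}{\theta_a}\cdot\theta_a\,k^{j-2}\frac{\bigl(2\pi(r-|v|)^2\bigr)^{j-1}}{(2j-2)!}
\le k^{j-1}\frac{\bigl(2\pi(r-|v|)^2\bigr)^{j-1}}{(2j-2)!}.
\]
Integrating against $\theta_z\,dv$ over $|v|\le r$ completes the induction.
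\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If $\diam(X)\le r$, then $\sum_jN_j(r)\ge n-1$. Since $\theta_z\le2k$,
\[
\PP(\diam\le r)\le\frac{\theta_z}{k}\cdot\frac{\cosh(r\sqrt{2\pi k})-1}{n-1}\le\frac{2e^{r\sqrt{2\pi k}}}{n-1}.
\]
Take $r=(1-\varepsilon/2)\log n/\sqrt{2\pi k}$, and use that $\Area/D\to1$ in probability.
\end{proof}

\section{Hyperelliptic components}

Let $\cH_d$ be the hyperelliptic component of complex dimension $d$, with unlabeled zeros, and put $w_d=m(\cH_d)$. It lies in $\cH(2g-2)$ if $d=2g$ and in $\cH(g-1,g-1)$ if $d=2g+1$. We allow $g=1$. In this section $\PP$ refers to $\cH_d$.

\subsection{Monogons}

The hyperelliptic involution $\iota$ fixes $d+1$ points other than the zeros. The quotient $X/\iota$ is a flat sphere with one vertex, the image of the zeros, and $d+1$ poles. An $\iota$-invariant triangulation, such as the Delaunay triangulation, presents $X/\iota$ as a triangulated polygon with $d+1$ sides, each folded onto itself at its midpoint. Any $d$ of the side vectors are period coordinates.

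A \emph{monogon of size $j$} is the flat disc with $j$ poles obtained from such a polygon with $j+1$ sides by folding all sides but one. A monogon of size $1$ is a folded segment, and we call it trivial. Areas and cylinders are always taken in the double cover.

Let $Q^j_v$ be the measure $e^{-\Area}\mathrm{Leb}$ on the monogons of size $j$ with boundary vector $\pm v$, using $j-1$ of the folded sides as coordinates. We take $v$ in the upper half-plane. By $\mathrm{SL}(2,\mathbb R)$-invariance, the total mass $Z_j$ of $Q_v^j$ does not depend on $v$. When monogons are glued, their coordinates and the gluing vectors together form coordinates of the result. The Campbell measures below are therefore products.

Almost surely, the image in $X/\iota$ of each cylinder is a monogon of size $2$; this is the pocket configuration of~\cite{AEZ16}. Its complement is a monogon of size $d-1$. In terms of the waist $v$, height $h$, and twist $\tau\in[0,|v|)$, the Campbell measure of cylinders is
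\begin{equation}\label{equ:campbell}
e^{-|v|h}\,dv\,dh\,d\tau\,dQ_v^{d-1}.
\end{equation}
Counting cylinders with their areas gives $Z_{d-1}=2c_{\mathrm{area}}(\cH_d)\,w_d$, where $c_{\mathrm{area}}$ is the area Siegel--Veech constant. By~\cite[Theorem~1 and Corollary~1]{EKZ14},
\[
c_{\mathrm{area}}(\cH_d)=\frac{d(d+1)}{2\pi^2(d-1)} .
\]
By~\eqref{equ:AEZ}, $w_d\asymp\pi^dd^{-5/2}$ and $w_d/w_{d-2}\to\pi^2$. Hence
\begin{equation}\label{equ:Z}
Z_j\asymp\pi^jj^{-3/2},\qquad Z_{d-1}\sim\frac{d\,w_d}{\pi^2}\sim d\,w_{d-2}.
\end{equation}

Call a cylinder \emph{$t$-tall} if its height exceeds $t\sqrt d$. By~\eqref{equ:campbell}, uniformly in $t>0$,
\begin{equation}\label{equ:intensity}
\E\,\#\{t\text{-tall cylinders}\}=\frac{Z_{d-1}}{w_d}\cdot\frac{\pi}{t^2d}=\frac{1+o(1)}{\pi t^2}.
\end{equation}
For fixed $t$, the cylinders with $|v|>d^{-1/3}$ contribute $o(1)$ to this expectation.

\subsection{The Palm distribution at a tall cylinder}

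\begin{lemma}\label{lem:palm}
Let $d\to\infty$ and $0\ne v=v_d\to0$. A monogon $M$ with distribution $Q_v^{d-1}/Z_{d-1}$ can be coupled to a random $X'\in\cH_{d-2}$ as follows. For each $t>0$, with probability tending to one, there is a partial matching between their cylinders that includes all $t$-tall cylinders of both and changes heights by a factor $1+o(1)$.
\end{lemma}

\begin{proof}
By rotation, assume that $v$ is a positive real number. Choose uniformly one of the $d-3$ upward vertical rays leaving the zeros of $X'$. It exits the Voronoi cell, after a distance $\rho$, through an edge dual to a Delaunay edge. Let $u$ be the vector of this Delaunay edge, oriented away from the initial zero, and let $\varphi\in(0,\pi)$ be its argument. Let $\alpha$ and $\beta$ be the angles opposite to it on the left and on the right. The ray passes between the two circumcenters exactly when
\begin{equation}\label{equ:ray}
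\alpha<\varphi<\pi-\beta .
\end{equation}

Cut $X'/\iota$ along this edge. We get monogons $A$ on the left and $B$ on the right, of total size $d-1$. If the edge is folded, one of them is trivial; we take this to be $B$ if $\varphi<\pi/2$ and $A$ otherwise. The triple $(u,A,B)$ determines $X'$ and the ray. Its distribution is a restriction of
\begin{equation}\label{equ:triple-law}
\frac1{(d-3)\,w_{d-2}}\sum_{j+j'=d-1}du\,dQ_u^j\,dQ_u^{j'} .
\end{equation}

We record some tightness. The integral of $\rho^2/2$ over all directions at the zeros is the area, so $\E\rho^2\lesssim1$ by rotation invariance. As $|u|\le2\rho$, the length $|u|$ is tight. By~\eqref{equ:Z}, the terms of~\eqref{equ:triple-law} in which the smaller size is $j$ have density $O(j^{-3/2})$ in $u$. So $1/|u|$ and the smaller size are tight. The area of the smaller monogon is tight as well, since its distribution under $Q_u^j$ depends only on $j$.

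We now build a monogon of size $d-1$ with boundary $v$. Suppose the size of $B$ is at most that of $A$. Take the triangle with vertices $0,v,u$. Glue $A$ to its left side, and glue $\zeta B$ to its right side, where $\zeta=(u-v)/u$ acts by complex multiplication. If $A$ is smaller, use the mirror construction with the triangle $-v,0,u$.

We check the Delaunay inequalities in the first case; the second is symmetric. A similarity preserves angles, so only the two new gluings matter. The new triangle has angle $\varphi$ opposite to $\zeta B$, and an angle less than $\pi-\varphi$ opposite to $A$. Thus~\eqref{equ:ray} gives both inequalities. If $B$ is trivial, the right side is folded, and the inequality there is $\varphi<\pi/2$. By Lemma~\ref{lem:unique}, applied to the double cover, the new triangle can be recovered from the monogon. The construction is therefore injective.

If $B$ has size $j'$, the Jacobian times the change in $e^{-\Area}$ is
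\[
|\zeta|^{2(j'-1)}\exp\bigl(-v\operatorname{Im}u-(|\zeta|^2-1)\Area(B)\bigr).
\]
By tightness, both $\zeta$ and this factor tend to $1$ in probability. The total masses $(d-3)w_{d-2}$ and $Z_{d-1}$ are asymptotic by~\eqref{equ:Z}. So the distribution of the new monogon is within $o(1)$ of $Q_v^{d-1}/Z_{d-1}$ in total variation.

Finally, a saddle connection that enters a cylinder is at least as long as the height of that cylinder. With probability tending to one, neither the cut nor a side of the new triangle enters a $t$-tall cylinder. These cylinders then lie in the two monogons, where heights change by a factor $1$ or $|\zeta|$.
\end{proof}

\begin{proposition}\label{prop:poisson}
The heights of the cylinders of $X\in\cH_d$, divided by $\sqrt d$, converge in distribution on $(0,\infty]$ to the Poisson point process with intensity $\frac2{\pi t^3}\,dt$.
\end{proposition}

\begin{proof}
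Let $I$ be a finite union of intervals bounded away from zero. Let $N_d$ count the rescaled heights in $I$, and put $\lambda=\int_I\frac2{\pi t^3}\,dt$. By~\eqref{equ:intensity}, $\E N_d\to\lambda$.

For $j\ge1$, the number $j\,\PP(N_d=j)$ is the expected number of cylinders counted by $N_d$ for which exactly $j-1$ others are counted. We compute it from~\eqref{equ:campbell}, where we may assume $|v|\le d^{-1/3}$. The other cylinders then lie in the complementary monogon. Since the limiting intensity has no atoms, Lemma~\ref{lem:palm} gives
\[
j\,\PP(N_d=j)=\lambda\,\PP(N_{d-2}=j-1)+o(1).
\]
Put $q_d=\PP(N_d=0)$, with $q_d=0$ for $d<2$. Iteration gives $\PP(N_d=j)=\frac{\lambda^j}{j!}q_{d-2j}+o(1)$. As $N_d$ is tight, $s_d:=\sum_{j\ge0}\frac{\lambda^j}{j!}q_{d-2j}$ tends to $1$. Inverting this convolution,
\[
q_d=\sum_{j\ge0}\frac{(-\lambda)^j}{j!}\,s_{d-2j}\longrightarrow e^{-\lambda}.
\]
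Convergence of the means and of the void probabilities implies convergence to the Poisson process, by Kallenberg's criterion~\cite[Chapter~4]{Kal17}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyp}}

It remains to show that the rest of the surface is small.

\begin{lemma}\label{lem:core}
Fix $\varepsilon>0$. With probability tending to one, $X\in\cH_d$ has no embedded disc of radius $2\varepsilon\sqrt d$, and its zeros are within distance $\varepsilon\sqrt d$ of each other.
\end{lemma}

\begin{proof}
A Delaunay edge cuts $X/\iota$ into two monogons, and the complement of a Delaunay triangle consists of three, some possibly trivial. By~\eqref{equ:Z}, the sums $\sum Z_jZ_{j'}$ and $\sum Z_jZ_{j'}Z_{j''}$ over sizes with total $d+1$ are $O(d\,w_d)$. So Delaunay edges have intensity $O(d)\,du$, and Delaunay triangles with sides $u,u'$ have intensity $O(d)\,e^{-|u\wedge u'|}\,du\,du'$. Together with~\eqref{equ:intensity} and Lemma~\ref{lem:cylinders}(2), this shows that with probability tending to one:
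\begin{itemize}
\item $\crad(X)\le\sqrt d\log d$;
\item every Delaunay triangle has area at most $10\log d$;
\item at most $\sqrt d$ Delaunay edges are shorter than $d^{-1/3}$.
\end{itemize}

Consider a triangle whose longest side is at least $\varepsilon\sqrt d$. Its second side is at least $\varepsilon\sqrt d/2$. By the circumradius formula, its third side is at most $80\log^2d/(\varepsilon^2\sqrt d)$, which is less than $d^{-1/3}$ for large $d$. There are thus at most $2\sqrt d$ such triangles, and their total area is $o(d)$.

These triangles contain all points at distance at least $\varepsilon\sqrt d$ from the zeros, which proves the first assertion. Moreover, one of the $d+1$ invariant Delaunay edges is shorter than $\varepsilon\sqrt d$. If there are two zeros, $\iota$ exchanges them, so this edge joins them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Since $\Area/d\to1$ in probability, the first assertion follows from Proposition~\ref{prop:poisson}.

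Let $h_1\ge h_2$ be the two largest heights, and fix $\varepsilon>0$. By Lemmas~\ref{lem:core} and~\ref{lem:cylinders}(2), with probability tending to one every point is within $4\varepsilon\sqrt d$ of a zero or lies in an $\varepsilon$-tall cylinder. We may also assume that these cylinders have circumference at most $d^{-1/3}$. They are then disjoint, and their boundaries are all within $O(\varepsilon\sqrt d)$ of one another.

Up to errors $O(\varepsilon\sqrt d)$, distances in $X$ are therefore those in a bouquet of circles whose lengths are the heights. Hence
\[
\crad(X)=\frac{h_1}2+O(\varepsilon\sqrt d),\qquad\diam(X)=\frac{h_1+h_2}2+O(\varepsilon\sqrt d).
\]
As $\varepsilon$ is arbitrary, this gives both limits in distribution.

On unit-area surfaces, $\diam\le4\crad\le4\max(h_1,2)$ by~\eqref{equ:trivial} and Lemma~\ref{lem:cylinders}(2). By~\eqref{equ:intensity} and the independence of area and shape, the probability that $h_1>t$ is $O(t^{-2})$, uniformly in $g$. So the expectations converge as well.

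Finally, $1/(\pi\mathsf h_j^2)$ has the Gamma distribution with parameter $j$. Thus
\[
\E\mathsf h_j=\frac{\Gamma(j-\frac12)}{\sqrt\pi\,\Gamma(j)},
\]
which gives $\E\mathsf h_1=1$ and $\E\mathsf h_2=\frac12$.
\end{proof}

\end{document}
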